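\documentclass[a4paper,10pt]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,fullpage,hyperref}

\newtheorem{defi}{Definition}[subsection]
\newtheorem{theo}[defi]{Theorem}
\newtheorem{cor}[defi]{Corollary}
\newtheorem{lem}[defi]{Lemma}
\newtheorem{rmk}[defi]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\eps}{\varepsilon}
\newcommand{\Ds}{{(-\Delta)}^s}
\newcommand{\dO}{\partial\Omega}
\newcommand{\M}{\mathsf{M}}
\newcommand{\Nt}{\mathcal{N}}
\newcommand{\V}{\mathcal{V}}
\newcommand{\avg}[2]{\langle #1\rangle_{#2}}

\begin{document}

\begin{center}
\Large{\bf\scshape large $s$-harmonic functions in lipschitz domains\\
and a comparison between fractional laplacians of different orders}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{center}
\begin{minipage}{425pt}\small
{\bf Abstract.} We solve the problem
$$
\left\{\begin{array}{ll}
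\Ds u=f & \hbox{ in }\Omega\\
u=g & \hbox{ in }\R^n\setminus\overline\Omega\\
Eu=h & \hbox{ on }\dO
\end{array}\right.
$$
in every bounded Lipschitz domain and for every $h\in L^2(\dO)$. Here $Eu$ is a multiple of the nontangential limit of $\delta^{1-s}u$, and $\delta$ is the distance to $\dO$. This rests on an analogue of Dahlberg's theorem: the fractional normal derivative of the Green function exists almost everywhere, is positive, and satisfies a reverse H\"older inequality. We deduce that in any Lipschitz domain $\Ds u+u^p=0$, $p>1$, has a boundary blow-up solution with zero exterior values if and only if $p<\frac{1+s}{1-s}$.

The main tool holds in all bounded open sets. If $\tau_s$ is the torsion function of $\Ds$, then
$$
s\ \longmapsto\ \big(\Gamma(1+s)\,\tau_s(x)\big)^{1/s}\quad\hbox{is nonincreasing on }(0,1].
$$
This also gives the sharp Friedland--Hayman inequality for the fractional Laplacian.
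\end{minipage}
\end{center}

\tableofcontents

\section{Introduction}

We are concerned with solutions that become infinite at the boundary of a nonsmooth domain, for equations involving the operator
$$
\Ds u(x)=\mathcal A(n,s)\,PV\int_{\R^n}\frac{u(x)-u(y)}{|x-y|^{n+2s}}\,dy,\qquad
\mathcal A(n,s)=\frac{s\,4^s\,\Gamma(n/2+s)}{\pi^{n/2}\,\Gamma(1-s)},
$$
where $n\geq2$ and $0<s<1$.
\smallskip

For the Laplacian, corners and edges do not change the form of the Dirichlet problem. Dahlberg \cite{dahlberg} proved that the harmonic measure of a Lipschitz domain has a density which satisfies a reverse H\"older inequality with exponent $2$, so that $L^2$ data are attained nontangentially. Jerison and Kenig \cite{jk1} derived this from the Rellich identity. The blow-up solutions of $\Delta u=u^p$ found by Keller \cite{keller} and Osserman \cite{osserman} also persist in Lipschitz domains. Only much thinner complements call for the tests of Dhersin and Le Gall \cite{dlg} and Labutin \cite{labutin}.
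\smallskip

For $\Ds$, blow-up is already a linear phenomenon. Abatangelo \cite{a1} showed that in a $C^{1,1}$ domain the Dirichlet problem has two boundary conditions: the exterior values, and the trace $Eu$ of $\delta^{1-s}u$ on $\dO$. The second is dual to the fractional normal derivative $D_s\phi=\lim\phi/\delta^s$; see also Grubb \cite{grubb}. The semilinear theory built on these objects, in Chen, Felmer and Quaas \cite{cfq}, Abatangelo \cite{a1,a2}, Ben Chrouda and Ben Fredj \cite{bb}, Nguyen and V\'eron \cite{nv} and Bio\v ci\'c, Vondra\v cek and Wagner \cite{bvw}, singles out the exponent $\frac{1+s}{1-s}$. Its sharp results use that the Green function decays exactly like $\delta^s$, which is false near a corner.

In Lipschitz domains one has the boundary Harnack principle and the Martin representation of Bogdan \cite{b97,b99}, the Green function estimates of Jakubowski \cite{jak}, and the relative Fatou theorem of Michalik and Ryznar \cite{mr}. These results compare $s$-harmonic functions with one another. They do not say whether $D_s$ and $E$ exist, nor whether $\delta^{s-1}$ is still the rate of explosion. We answer both questions.
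\smallskip

The classical argument plays two conserved quantities against each other: the flux $\int\partial_\nu G$ and the Rellich integral $\int|\partial_\nu G|^2$. The second has a fractional counterpart, the Pohozaev identity of Ros-Oton and Serra \cite{rs2}.\footnote{We also recall, without having been able to consult it, a recent announcement by Colombo, Fern\'andez-Real and Ros-Oton of an $L^2$ theory for \emph{exterior} data in Lipschitz domains, based on this identity. We do not use it, and we claim no priority for the square estimate contained in Lemma \ref{poho}.} The first has none, since the harmonic measure of $\Ds$ lives outside $\overline\Omega$. Nothing then prevents $(G/\delta^s)^2$ from concentrating on a null subset of $\dO$. We replace the conservation of flux by a pointwise inequality between operators of different orders, which carries Dahlberg's theorem over from $s=1$ to every $s<1$.

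\subsection{The singular trace in a Lipschitz domain}

Write $\delta(x)=\mathrm{dist}(x,\dO)$, and let $\sigma$ be the surface measure. For $\theta\in\dO$ and $N\geq2$ put
$$
\V_N(\theta)=\{x\in\Omega:|x-\theta|<N\delta(x)\}.
$$
A \emph{nontangential limit} at $\theta$, written nt-lim, is a limit inside $\V_N(\theta)$ for every $N$.

\begin{defi} Whenever the limits exist, we set
$$
D_s\phi(\theta)=\operatorname*{nt-lim}_{x\to\theta}\frac{\phi(x)}{\delta(x)^s},\qquad
Eu(\theta)=\Gamma(s)\Gamma(1+s)\operatorname*{nt-lim}_{x\to\theta}\delta(x)^{1-s}u(x).
$$
The associated maximal function is $\Nt u(\theta)=\sup_{\V_2(\theta)}\delta^{1-s}|u|$.
\end{defi}

\subsection{Hypotheses and main results}

\subsection*{A comparison between different orders}

Let $\Omega$ be any bounded open set and $0<s\leq1$. The torsion function $\tau_s=\tau_s^\Omega$ is the Green potential of $1$. It solves $\Ds\tau_s=1$ in $\Omega$ with zero exterior values, and it is the mean exit time of the corresponding process. For $x\in\Omega$ define a mean radius $R_\Omega(x)$ by
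$$
\log R_\Omega(x)=\log\delta(x)+\frac1{|S^{n-1}|}\int_{\Omega\setminus B(x,\delta(x))}\frac{dy}{|x-y|^n}.
$$

\begin{theo}\label{orders} Let $\Omega\subset\R^n$ be bounded and open, and let $x\in\Omega$. Then
\begin{equation}\label{mono}
\big(\Gamma(1+t)\,\tau_t(x)\big)^{1/t}\ \leq\ \big(\Gamma(1+s)\,\tau_s(x)\big)^{1/s}\qquad\hbox{for }0<s<t\leq1.
\end{equation}
Moreover, with $c_n=\frac14\exp\big(-\Gamma'(n/2)/\Gamma(n/2)\big)$,
\begin{equation}\label{twosided}
\tau_1(x)^s\ \leq\ \Gamma(1+s)\,\tau_s(x)\ \leq\ \big(c_nR_\Omega(x)^2\big)^s\qquad\hbox{for }0<s\leq1.
\end{equation}
\end{theo}

In the unit ball $R_\Omega(x)^2=1-|x|^2$, and the three terms of \eqref{twosided} are asymptotically equal as $n\to\infty$. So neither inequality can be improved by a factor independent of the dimension.

The closest results we know are the eigenvalue inequalities of DeBlassie \cite{deblassie} and Chen and Song \cite{cs}, and the study of $s\mapsto\tau_s$ by Jarohs, Salda\~na and Weth \cite{jsw}. The subordination argument behind the former bounds $\Gamma(1+s)\tau_s$ from below by the $s$-th moment of the Brownian exit time. In a smooth domain that moment is $o(\delta^s)$, so it misses the boundary behaviour which \eqref{twosided} captures.

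Let now $\mathcal C\neq\R^n$ be a nonempty open cone with vertex $0$. By Ba\~nuelos and Bogdan \cite[Theorem 3.2]{bab} there is, up to a factor, exactly one locally bounded nonnegative function $\not\equiv0$ that vanishes outside $\mathcal C$ and is regular $s$-harmonic in the bounded open subsets of $\mathcal C$. It is homogeneous of a degree $\gamma_s(\mathcal C)\in[0,2s)$.

\begin{cor}\label{cones} The function $s\mapsto\gamma_s(\mathcal C)/s$ is nondecreasing on $(0,1)$, and
$$
\gamma_s(\mathcal C)\ \geq\ 2s\Big(1-\frac{|\mathcal C\cap B_1|}{|B_1|}\Big).
$$
In particular $\gamma_s(\mathcal C_1)+\gamma_s(\mathcal C_2)\geq2s$ for any two disjoint cones, with equality for complementary half-spaces.
\end{cor}

For $s=1$ the last inequality is that of Friedland and Hayman \cite{fh}, on which the monotonicity formula of Alt, Caffarelli and Friedman \cite{acf} rests. The fractional version of that formula, due to Terracini, Verzini and Zilio \cite{tvz}, involves the exponent $\nu^{ACF}=\frac12\inf\big(\gamma_s(\mathcal C_1)+\gamma_s(\mathcal C_2)\big)\in(0,s]$. Its value was left open there and in Terracini, Tortone and Vita \cite{ttv}. The corollary shows that $\nu^{ACF}=s$.

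\subsection*{The Dirichlet problem}

From now on $\Omega$ is a bounded Lipschitz domain, with no restriction on its Lipschitz constant. Let $G$ be its Green function for $\Ds$. Fix $x_0\in\Omega$ and put $\varphi=\min\{G(x_0,\cdot),1\}$. We write $\Delta_r(\theta)=\dO\cap B(\theta,r)$, and $\avg{k}{\Delta}$ for the $\sigma$-average of $k$ on $\Delta$. There is $\kappa>0$ such that, for $\theta\in\dO$ and $0<r\leq2\,\mathrm{diam}\,\Omega$, we can choose a point $A_r(\theta)$ with $B(A_r(\theta),\kappa r)\subset\Omega\cap B(\theta,r)$.

\begin{theo}\label{dahl} For $\sigma$-a.e.\ $\theta\in\dO$ the limit
$$
M(x,\theta)=\operatorname*{nt-lim}_{y\to\theta}\frac{G(x,y)}{\delta(y)^s}
$$
exists for all $x\in\Omega$, and it is positive and finite. There are $q_0\in(1,2)$ and $C$ such that $k=M(x_0,\cdot)$ satisfies, on every $\Delta=\Delta_r(\theta)$ with $r\leq2\,\mathrm{diam}\,\Omega$,
\begin{equation}\label{RH}
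\avg{k^{q_0'}}{\Delta}^{1/q_0'}\leq C\avg{k}{\Delta},\qquad
\frac1C\,\avg{k}{\Delta}\leq\frac{\varphi(A_r(\theta))}{r^s}\leq C\avg{k}{\Delta}.
\end{equation}
\end{theo}

Put $\M h(x)=\int_{\dO}M(x,\theta)h(\theta)\,d\sigma(\theta)$ in $\Omega$ and $\M h=0$ outside. Let $P(x,y)=-\Ds G(x,\cdot)(y)$, $y\notin\overline\Omega$, be the Poisson kernel.

\begin{theo}\label{dirichlet} Let $q_0<q\leq\infty$, $h\in L^q(\dO)$, $f\in L^\infty(\Omega)$ and $g\in L^\infty(\R^n\setminus\overline\Omega)$. The problem
$$
\left\{\begin{array}{ll}
\Ds u=f & \hbox{ in }\Omega\\
u=g & \hbox{ in }\R^n\setminus\overline\Omega\\
Eu=h & \hbox{ a.e.\ on }\dO
\end{array}\right.
$$
has exactly one solution $u\in L^1(\Omega)\cap C(\Omega)$ with $\Nt u\in L^q(\dO)$. It is $u=Gf+Pg+\M h$, and
$$
\|\Nt u\|_{L^q}\leq C\big(\|f\|_{L^\infty}+\|g\|_{L^\infty}+\|h\|_{L^q}\big).
$$
For every $\phi=G\psi$ with $\psi\in C_c^\infty(\Omega)$,
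\begin{equation}\label{parts}
\int_\Omega u\,\Ds\phi=\int_\Omega f\phi-\int_{\R^n\setminus\overline\Omega}g\,\Ds\phi+\int_{\dO}h\,D_s\phi\,d\sigma.
\end{equation}
Finally, the $s$-harmonic function $\M1$ satisfies $C^{-1}\delta^{s-1}\leq\M1\leq C\delta^{s-1}$ in the whole of $\Omega$.
\end{theo}

Thus large $s$-harmonic functions explode at the same rate as in a ball, although the decay of $G$ varies from one boundary point to another.

\subsection*{The nonlinear problem}

Let $F:[0,\infty)\to[0,\infty)$ be continuous and nondecreasing, with $F(0)=0$. By a solution of
\begin{equation}\label{nl}
\left\{\begin{array}{ll}
\Ds u=-F(u) & \hbox{ in }\Omega\\
u=0 & \hbox{ in }\R^n\setminus\Omega
\end{array}\right.
\end{equation}
we mean a nonnegative $u\in L^1(\Omega)\cap C(\Omega)$ that satisfies the equation in the sense of distributions. It is \emph{large} if $u(x)\to+\infty$ as $\delta(x)\to0$.

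\begin{theo}[Prescribed trace]\label{general} Let $h\in L^\infty(\dO)$, $h\geq0$, $h\not\equiv0$. Problem \eqref{nl} has a solution with $Eu=h$ a.e.\ and $\delta^{1-s}u$ bounded if and only if
\begin{equation}\label{cond}
\int_1^{\infty}F(t)\,t^{-2/(1-s)}\,dt<\infty.
\end{equation}
This solution is unique, and $\delta^{1-s}(u-\M h)\to0$ uniformly as $\delta\to0$.
\end{theo}

\begin{theo}[Large solutions]\label{power} Let $F(t)=t^p$ with $p>1$. If $p<\frac{1+s}{1-s}$, problem \eqref{nl} has a large solution. If $p\geq\frac{1+s}{1-s}$, its only solution is $u=0$.
\end{theo}

The last four theorems use the Lipschitz hypothesis in an essential way. We do not obtain a test for large solutions in arbitrary open sets comparable to those of \cite{dlg,labutin}.
\smallskip

Section \ref{sec-orders} contains the proof of \eqref{mono}, Section \ref{sec-linear} the linear theory, and Section \ref{sec-nl} the nonlinear results. The upper bound in \eqref{twosided} and Corollary \ref{cones} are proved in the Appendix and are not used elsewhere.

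\subsection*{Notations}

We write $a\asymp b$ when $a/b$ lies between two positive constants, and $q'=q/(q-1)$. Green potentials, and all other functions given only on $\Omega$, are extended by zero. We use freely the maximum principle, Kato's inequality, and the interior and boundary regularity theory in \cite{rs1}.

\section{A comparison between different orders}\label{sec-orders}

We pass to the extension problem and change the unknown so that the order enters the equation only through a first order term. A sup-convolution then forces that term to have a sign. To see that the sup-convolution is still a subsolution we double the variables, as in Ishii and Lions \cite{il}, and use the mirror coupling of Lindvall and Rogers \cite{lr}.

\subsection{A change of unknown}

Here $\Omega$ is smooth and bounded, and $0<s<1$. Points of $\R^{n+1}_+$ are written $X=(x,y)$ with $y>0$, and $e$ is the unit vector of the $y$-axis. Put
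$$
\mathcal L_s=\Delta+\frac{1-2s}{y}\,\partial_y,\qquad T_s=\Gamma(1+s)\,\tau_s,\qquad b_s=4^{-s}\,\Gamma(1-s).
$$
Let $V_s$ be the Caffarelli--Silvestre extension of $T_s$, see \cite{caffsil}. It is smooth and positive in $\R^{n+1}_+$ and continuous up to $y=0$. It satisfies $\mathcal L_sV_s=0$, and $V_s\leq Cy^{2s}|X|^{-n-2s}$ for large $|X|$. The coefficient of $y^{2s}$ in the extension of a function $v$ is $-\frac{\Gamma(1-s)}{4^s\Gamma(1+s)}\Ds v$. Hence
\begin{equation}\label{expansion}
V_s(x,y)=T_s(x)-b_s\,y^{2s}+o(y^{2s})\qquad\hbox{as }y\downarrow0,\ x\in\Omega.
\end{equation}

Define an increasing diffeomorphism $\Phi_s:\R\to(0,\infty)$ by
$$
\Phi_s(\zeta)=s\int_{-\infty}^\zeta\exp\Big(sr-\frac{e^{-r}}4\Big)\,dr.
$$
The substitution $v=e^{-r}/4$ gives $e^{s\zeta}-\Phi_s(\zeta)=4^{-s}s\int_{e^{-\zeta}/4}^\infty(1-e^{-v})v^{-1-s}\,dv$. Therefore
\begin{equation}\label{Phi}
0<e^{s\zeta}-\Phi_s(\zeta)<b_s,\qquad\lim_{\zeta\to+\infty}\big(e^{s\zeta}-\Phi_s(\zeta)\big)=b_s.
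\end{equation}
We have $\Phi_s''=(s+e^{-\zeta}/4)\Phi_s'$ and $\mathcal L_s(y^{2s}v)=y^{2s}\big(\Delta v+(1+2s)v_y/y\big)$. So, for any smooth function $\zeta(X)$,
\begin{equation}\label{change}
\mathcal L_s\big(y^{2s}\Phi_s(\zeta)\big)=y^{2s}\,\Phi_s'(\zeta)\,\big(Q\zeta+s\,H\zeta\big),
\end{equation}
where the operators
$$
Q\zeta=\Delta\zeta+\frac{\zeta_y}{y}+\frac{e^{-\zeta}}{4}|\nabla\zeta|^2,\qquad
H\zeta=|\nabla\zeta|^2+\frac{2\zeta_y}{y}=\Big|\nabla\zeta+\frac ey\Big|^2-\frac1{y^2}
$$
do not depend on $s$.

\subsection{A two-point function}

Let $J(x,y)=(x,-y)$. For $X=(x,y)$ and $X'=(x',y')$ put
$$
d_1=|X-X'|,\qquad d_2=|X-JX'|,\qquad S(X,X')=d_1+d_2.
$$
The function $S$ is symmetric, $S\geq2\max\{y,y'\}$, and $S(X,X)=2y$. We denote by $\nabla'$ the gradient in $X'$.

\begin{lem}\label{twopoint} Let $X\neq X'$ belong to $\R^{n+1}_+$. Put $\mathsf a=(X-X')/d_1$ and $\mathcal R=I-2\,\mathsf a\otimes\mathsf a$. Then
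\begin{gather}
\frac{S_y}{y}=\frac{|\nabla S|^2}{S},\qquad\frac{S_{y'}}{y'}=\frac{|\nabla'S|^2}{S},\qquad
|\nabla S|^2+\frac{4y'^2}{S^2}|\nabla'S|^2=4,\label{first}\\
\Delta_v\log S(X+v,X'+\mathcal Rv)\Big|_{v=0}=-\frac{|\nabla S|^2+|\nabla'S|^2}{S^2}.\label{second}
\end{gather}
\end{lem}

\begin{proof} Put $\mathsf b=(X-JX')/d_2$ and $\xi=|x-x'|$. We have $d_2-d_1=4yy'/S$, $\nabla S=\mathsf a+\mathsf b$ and $d_2\mathsf b-d_1\mathsf a=2y'e$. It follows that
$$
|\nabla S|^2=2+2\,\mathsf a\cdot\mathsf b=\frac{S^2-4y'^2}{d_1d_2},\qquad
S_y=\frac{y-y'}{d_1}+\frac{y+y'}{d_2}=\frac yS\cdot\frac{S^2-4y'^2}{d_1d_2}.
$$
The same formulas hold with $X$ and $X'$ exchanged. This gives the first two identities in \eqref{first}. The left-hand side of the third equals $\big(S^2-(d_2-d_1)^2\big)/(d_1d_2)=4$. Also, since $d_1^2+d_2^2=2(\xi^2+y^2+y'^2)$,
\begin{equation}\label{sumgrad}
|\nabla S|^2+|\nabla'S|^2=4+\frac{4\xi^2}{d_1d_2}.
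\end{equation}

Let $Z=I-J\mathcal R$. For small $v$,
$$
\Sigma(v):=S(X+v,X'+\mathcal Rv)=d_1+2\,\mathsf a\cdot v+|d_2\mathsf b+Zv|.
$$
If $\xi=0$, then $Z=0$. Otherwise $J\mathcal R$ is a rotation of the plane $\Pi$ spanned by $\mathsf a$ and $e$, through twice the angle between these vectors. So $Z$ vanishes on $\Pi^\perp$ and is a similarity of ratio $2\xi/d_1$ on $\Pi$. Moreover $\mathsf b\in\Pi$ and $Z\mathsf a=\mathsf a+J\mathsf a=2(x-x',0)/d_1$. In both cases we get, at $v=0$,
$$
\Delta\Sigma=\frac{4\xi^2}{d_1^2d_2},\qquad
|\nabla\Sigma|^2=|2\mathsf a+Z^T\mathsf b|^2=4+\frac{8\xi^2}{d_1d_2}+\frac{4\xi^2}{d_1^2}.
$$
Hence $S\Delta\Sigma-|\nabla\Sigma|^2=-4-4\xi^2/(d_1d_2)$, and \eqref{second} follows from \eqref{sumgrad}.
\end{proof}

\subsection{The monotonicity: proof of (\ref{mono})}

In the first three steps $\Omega$ is smooth and $0<s<t<1$.
\smallskip

{\it Step 1: the envelope.} Fix $\lambda\in(0,1)$ and define $\zeta$ and $w$ in $\R^{n+1}_+$ by
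$$
\lambda V_t=y^{2t}\,\Phi_t(\zeta),\qquad w=y^2e^\zeta.
$$
By \eqref{change} we have $Q\zeta+tH\zeta=0$. The decay of $V_t$ shows that $\zeta\to-\infty$ as $|X|\to\infty$. By \eqref{Phi}, $w$ extends continuously to $y=0$, with $w(x,0)=(\lambda T_t(x))^{1/t}$. By \eqref{expansion} and \eqref{Phi},
\begin{equation}\label{growth}
w(x,y)^t=w(x,0)^t+(1-\lambda)\,b_t\,y^{2t}+o(y^{2t})\qquad\hbox{for }x\in\Omega.
\end{equation}
Define $\tilde\zeta$ in $\R^{n+1}_+$ by
\begin{equation}\label{envelope}
e^{\tilde\zeta(X)}=\sup_{X'\in\overline{\R^{n+1}_+}}\frac{4\,w(X')}{S(X,X')^2}.
\end{equation}
The choice $X'=X$ gives $\tilde\zeta\geq\zeta$. The function $\tilde\zeta$ is locally Lipschitz, because $|\nabla\log S|\leq1/y$.

When $y'>0$, the quotient in \eqref{envelope} is at most $e^{\zeta(X')}$. It therefore tends to $0$ as $|X'|\to\infty$, uniformly in $X$. So the supremum is attained, and $\tilde\zeta(X)\to-\infty$ as $|X|\to\infty$.

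\emph{Every maximum point has $y'>0$.} Indeed, a maximum point $(x',0)$ would have $x'\in\Omega$. But as $y'$ increases from $0$, the function $S$ changes by $O(y'^2)$, while $w$ grows by a positive multiple of $y'^{2t}$ by \eqref{growth}.

Finally, $y^2e^{\tilde\zeta(X)}=\sup_{X'}w(X')(2y/S)^2$ and $2y\leq S$. When $X\to(z,0)$, the points $X'$ outside a fixed neighbourhood of $(z,0)$ contribute $O(y^2)$. Hence $y^2e^{\tilde\zeta(X)}\to w(z,0)$. By \eqref{Phi}, the function
$$
U=y^{2s}\,\Phi_s(\tilde\zeta)
$$
is continuous on $\overline{\R^{n+1}_+}$ and satisfies
\begin{equation}\label{U}
U(x,0)=w(x,0)^s,\qquad U\geq w^s-b_s\,y^{2s}.
\end{equation}

{\it Step 2: $U$ is a subsolution of order $s$.} We claim that
\begin{equation}\label{claim}
\hbox{if $\eta$ is smooth, $\eta\geq\tilde\zeta$ and $\eta(X)=\tilde\zeta(X)$ at some $X\in\R^{n+1}_+$, then }(Q\eta+sH\eta)(X)\geq0.
\end{equation}
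Let $X'$ be a maximum point in \eqref{envelope}. The function
$$
\Psi(Y,Y')=\log\big(4w(Y')\big)-2\log S(Y,Y')-\eta(Y)
$$
is nonpositive and vanishes at $(X,X')$.

Suppose first that $X'=X$. We have $S(X,X+v)=2y+|v|+e\cdot v+O(|v|^2)$. Maximality in $Y'$ thus gives $|\nabla\log w-e/y|\leq1/y$ at $X$, which says that $H\zeta(X)\leq0$. Also $\eta$ touches $\zeta$ from above at $X$. So, at this point,
$$
Q\eta+sH\eta\ \geq\ Q\zeta+sH\zeta\ =\ (s-t)H\zeta\ \geq\ 0.
$$

Suppose now that $X'\neq X$. We evaluate $\eta$ at $X$, and $w$ and $\zeta$ at $X'$. The conditions $\Psi=0$ and $\nabla\Psi=0$ read
$$
e^{\eta}=\frac{4y'^2e^{\zeta}}{S^2},\qquad\nabla\eta=-\frac{2\nabla S}{S},\qquad\nabla\log w=\frac{2\nabla'S}{S}.
$$
The first two identities in \eqref{first} give
\begin{equation}\label{drifts}
\frac{\eta_y}{y}=-\frac{2|\nabla S|^2}{S^2},\qquad\frac{(\log w)_y}{y'}=\frac{2|\nabla'S|^2}{S^2}.
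\end{equation}
Hence $H\eta=0$, and $H\zeta=|\nabla\log w|^2-2(\log w)_y/y'=0$. Using also the third identity,
$$
|\nabla\zeta|^2=-\frac{2\zeta_y}{y'}=\frac4{y'^2}-\frac{4|\nabla'S|^2}{S^2}=\frac{|\nabla S|^2}{y'^2},
\qquad\hbox{so that}\qquad e^{-\eta}|\nabla\eta|^2=e^{-\zeta}|\nabla\zeta|^2.
$$
The Laplacian of $v\mapsto\Psi(X+v,X'+\mathcal Rv)$ is nonpositive at $v=0$, and $\mathcal R$ is orthogonal. By \eqref{second} and \eqref{drifts},
$$
\Delta\eta+\frac{\eta_y}{y}\ \geq\ \Delta\log w+\frac{(\log w)_y}{y'}\ =\ \Delta\zeta+\frac{\zeta_y}{y'},
$$
where the equality holds because $\Delta+y^{-1}\partial_y$ annihilates $\log y$. We conclude that
$$
Q\eta+sH\eta\ =\ Q\eta\ \geq\ Q\zeta\ =\ Q\zeta+tH\zeta\ =\ 0.
$$
This proves \eqref{claim}.
\smallskip

{\it Step 3: comparison.} Fix $\Lambda>1$ and $0<\eps<s(\Lambda-1)b_s$, and put
$$
W=\Lambda V_s+\eps\Big(1+\int_0^yr^{2s-1}(1+e^{-r})\,dr\Big).
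$$
Then $\mathcal L_sW=-\eps y^{2s-1}e^{-y}<0$ and $W\geq\eps\big(1+y^{2s}/(2s)\big)$. Since $\tilde\zeta\to-\infty$ at infinity, $U<W$ outside a compact set. Suppose that $U-W$ has a positive maximum $m$, attained at $X=(x,y)$.

If $y>0$, define $\eta$ by $y^{2s}\Phi_s(\eta)=W+m$. Then $\eta\geq\tilde\zeta$ with equality at $X$, and $Q\eta+sH\eta<0$ by \eqref{change}. This contradicts \eqref{claim}.

If $y=0$, then $w(x,0)>0$, so $x\in\Omega$. By \eqref{expansion}, \eqref{growth} and \eqref{U}, for small $r>0$,
$$
(U-W)(x,r)\ \geq\ m+\Big((\Lambda-1)b_s-\frac\eps s\Big)r^{2s}+o(r^{2s})\ >\ m,
$$
which is again a contradiction.

Therefore $U\leq W$. On $y=0$ this reads $(\lambda T_t)^{s/t}\leq\Lambda T_s+\eps$. Let $\eps\to0$, and then $\lambda,\Lambda\to1$.
\smallskip

{\it Step 4: $t=1$, and general sets.} Let $\Omega$ be smooth and $\eps>0$. Mollifying $(\tau_1-\eps)_+$, we find $\phi\in C_c^\infty(\Omega)$ with $\phi\geq\tau_1-2\eps$ in $\Omega$ and $-\Delta\phi\leq1$. As $t\uparrow1$, $(-\Delta)^t\phi\to-\Delta\phi$ uniformly, so $\phi\leq(1+o(1))\tau_t$. Thus $\tau_1\leq\liminf_{t\uparrow1}\tau_t$, and \eqref{mono} extends to $t=1$.

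Any bounded open set is an increasing union of smooth ones, whose torsion functions increase to its own. This proves \eqref{mono}, and with it the lower bound in \eqref{twosided}.\qed

\section{Linear theory in Lipschitz domains}\label{sec-linear}

\subsection{Preliminaries on Green functions and Martin kernels}

Put $d=\mathrm{diam}\,\Omega$ and
$$
a(\theta,r)=r^{-s}\varphi(A_r(\theta)),\qquad 0<r\leq2d.
$$
In a $C^{1,1}$ domain $a\asymp1$. We shall use the following known facts. Constants depend on $\Omega$, $x_0$ and $s$.

\begin{description}
\item[\it (P1)] (\cite[Lemmas 3--5]{b97} and the Harnack inequality.) We have $a(\theta,r)\asymp a(\theta',r')$ when $r\asymp r'$ and $|\theta-\theta'|\leq Cr$. There are $0<\alpha_1\leq\alpha_2<2s$ such that
$$
c\Big(\frac{\delta(x)}r\Big)^{\alpha_2}\leq\frac{\varphi(x)}{\varphi(A_r(\theta))}\leq C\Big(\frac{\delta(x)}r\Big)^{\alpha_1},\qquad x\in\Omega\cap B(\theta,r).
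$$

\item[\it (P2)] (Boundary Harnack principle, \cite{b97}.) Let $r$ be small. Let $u,v\geq0$ in $\R^n$ be positive and $s$-harmonic in $\Omega\cap B(\theta,2r)$, and let them vanish continuously on $B(\theta,2r)\setminus\Omega$. Then, for some $\alpha>0$,
$$
\Big|\log\frac uv(x)-\log\frac uv(y)\Big|\leq C\Big(\frac{|x-y|}{r}\Big)^\alpha,\qquad x,y\in\Omega\cap B(\theta,r).
$$

\item[\it (P3)] (\cite{jak}.) If $\theta\in\dO$ is a point nearest to $x$ and $\rho=\delta(x)+|x-y|$, then
$$
G(x,y)\asymp|x-y|^{2s-n}\,\frac{\varphi(x)\varphi(y)}{\varphi(A_\rho(\theta))^2}.
$$

\item[\it (P4)] (\cite{b99}.) The Martin kernel $K(x,\theta)=\lim_{y\to\theta}G(x,y)/\varphi(y)$ exists for every $\theta\in\dO$, locally uniformly in $x$. The nonnegative $s$-harmonic functions in $\Omega$ that vanish outside $\Omega$ are the integrals $K\mu=\int K(\cdot,\theta)\,d\mu(\theta)$ of finite positive measures on $\dO$.

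\item[\it (P5)] (\cite{dahlberg,jk2}.) Let $G_1$ be the Green function of $-\Delta$ and $\omega$ the classical harmonic measure, both with pole $x_0$. For small $r$ we have $G_1(A_r(\theta))\asymp r^{2-n}\omega(\Delta_r(\theta))$. Moreover $d\omega=k_1\,d\sigma$, with $\avg{k_1^2}{\Delta}\leq C\avg{k_1}{\Delta}^2$ on all surface balls. The boundary Harnack principle holds for $-\Delta$.
\end{description}

By (P1) and (P3),
\begin{equation}\label{martin}
K(x,\theta)\asymp\frac{\varphi(x)}{|x-\theta|^n\,a(\theta,|x-\theta|)^2}.
\end{equation}
Let $\mu\geq0$, $r\leq2d$ and $|x-\theta|\leq r\leq N\delta(x)$. Splitting $\dO$ into dyadic annuli around $\theta$ we get, with constants depending on $N$,
\begin{equation}\label{dyadic}
c\,\frac{\mu(\Delta_r(\theta))}{r^n\,a(\theta,r)^2}\ \leq\ \frac{K\mu(x)}{\varphi(x)}\ \leq\ C\sum_{R=2^jr\leq2d,\ j\geq0}\frac{\mu(\Delta_R(\theta))}{R^n\,a(\theta,R)^2}.
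\end{equation}

\subsection{The Pohozaev measure}

We say that $\Omega$ is \emph{starlike} if $x_0=0$ and $\Omega$ is star-shaped with respect to a ball centred at $0$. In this case put
$$
Z(y)=(2s-n)\,G(0,y)-y\cdot\nabla_yG(0,y).
$$

\begin{lem}\label{poho} Let $\Omega$ be starlike. Then $Z=K\mu$ for a positive measure $\mu$ which satisfies
\begin{equation}\label{mu}
\mu(\Delta_r(\theta))\asymp r^{n-1}a(\theta,r)^2,\qquad\theta\in\dO,\ 0<r\leq2d.
\end{equation}
In particular $\mu$ is doubling.
\end{lem}

\begin{proof} The Green function of $\lambda\Omega$ with pole $0$ is $\lambda^{2s-n}G(0,y/\lambda)$, and it increases with $\lambda$. Its derivative at $\lambda=1$ is $Z$, so $Z\geq0$.

A positive $s$-harmonic function $v$ satisfies $|\nabla v|\leq Cv/\delta$, see \cite{bkn}. So, near $\dO$, we have $|\nabla G(0,\cdot)|\leq C\varphi/\delta\leq C\delta^{\alpha_1-1}$, which is integrable. Since $G(0,\cdot)$ is continuous across $\dO$, the formula for $Z$ holds in $\mathcal D'(\R^n)$, with $Z\in L^1$ and $Z=0$ outside $\Omega$. We use $\Ds(y\cdot\nabla v)=2s\Ds v+y\cdot\nabla\Ds v$ and $y\cdot\nabla\delta_0=-n\delta_0$, where $\delta_0$ is the Dirac mass. They give $\Ds Z=0$ in $\Omega$. By (P4), $Z=K\mu$.

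We next show that $Z\asymp\varphi/\delta$ near $\dO$. The upper bound has just been seen. Fix $x$ near $\dO$ and write $\delta=\delta(x)$. For $y\in B(x,\delta/2)$,
$$
|y|^{n-2s}G(0,y)=\int_{|y|}^\infty\rho^{\,n-2s-1}Z\Big(\rho\frac{y}{|y|}\Big)\,d\rho.
$$
Since $\Omega$ is starlike, this ray leaves $\Omega$ within distance $C\delta$ of $y$. Integration in $y$ gives $\delta^n\varphi(x)\leq C\delta\int_{B(x,C\delta)}Z$. The Harnack inequality and the Poisson formula for $B(x,\delta/2)$ give $\int_{B(x,C\delta)}Z\leq C\delta^nZ(x)$. The lower bound follows.

Now apply \eqref{dyadic} at $x=A_r(\theta)$, with $r$ small. Its first inequality gives the upper bound in \eqref{mu}, which is trivial for large $r$. Insert this bound in the terms with $j>m$ of its second inequality:
$$
\frac cr\ \leq\ C_m\,\frac{\mu(\Delta_{2^mr}(\theta))}{r^n\,a(\theta,r)^2}+\frac{C\,2^{-m}}{r}.
$$
Fix $m$ so large that the last term is absorbed. By (P1), this is the lower bound in \eqref{mu} at radius $2^mr$. Large radii follow by monotonicity.
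\end{proof}

\subsection{Absolute continuity}

The next lemma is where Theorem \ref{orders} takes the place of the conservation of flux.

\begin{lem}\label{lower} For small $R$, $\theta'\in\Delta_R(\theta)$ and $0<r\leq R$,
$$
\frac{a(\theta',r)}{a(\theta,R)}\ \geq\ c\,\bigg(\frac{\avg{k_1}{\Delta_r(\theta')}}{\avg{k_1}{\Delta_R(\theta)}}\bigg)^{s}.
$$
\end{lem}

\begin{proof} Let $D=\Omega\cap B(\theta,NR)$, where $N$ is a large constant depending only on $\Omega$, and write $A=A_R(\theta)$.

There is a ball $B'\subset\Omega$ of radius $\asymp R$, at distance $\asymp R$ from $D$, on which $\varphi\asymp\varphi(A)$. Since $\varphi$ is $s$-superharmonic in $\Omega$, we have $\Ds(\varphi\mathbf 1_{\R^n\setminus B'})\geq cR^{-2s}\varphi(A)$ in $D$. By the maximum principle,
$$
\tau_s^D\leq CR^{2s}\,\frac{\varphi}{\varphi(A)}\qquad\hbox{in }D.
$$

If $N$ is large, $D$ contains a ball $B''$ of radius $\asymp R$ which is far from $B(\theta,2R)$ and is joined to $A$ by a Harnack chain in $D$ of bounded length. The classical Green potential of $\mathbf 1_{B''}$ in $D$ is at most $\tau_1^D$. It is harmonic off $B''$, and at least $cR^2$ at $A$. By the boundary Harnack principle for $-\Delta$,
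$$
\tau_1^D\geq cR^2\,\frac{G_1}{G_1(A)}\qquad\hbox{in }\Omega\cap B(\theta,2R).
$$

Theorem \ref{orders} in $D$ gives $(\tau_1^D)^s\leq\Gamma(1+s)\tau_s^D$. At the point $A_r(\theta')$ we obtain
$$
\frac{\varphi(A_r(\theta'))}{\varphi(A)}\geq c\,\Big(\frac{G_1(A_r(\theta'))}{G_1(A)}\Big)^s,
$$
and (P5) concludes the proof.
\end{proof}

\begin{lem}\label{Ainfty} Let $\Omega$ be starlike. Then $d\mu=w\,d\sigma$ with $w>0$ a.e., and $\avg{w^{1+\eps}}{\Delta}\leq C\avg{w}{\Delta}^{1+\eps}$ on all surface balls, for some $\eps>0$.
\end{lem}

\begin{proof} Let $w$ be the density of the absolutely continuous part of $\mu$, and let $\Delta=\Delta_R(\theta)$ with $R$ small. Square the inequality of Lemma \ref{lower}, use \eqref{mu}, and let $r\to0$. This gives
$$
w\ \geq\ c\,\frac{\mu(\Delta)}{\sigma(\Delta)}\Big(\frac{k_1}{\avg{k_1}{\Delta}}\Big)^{2s}\qquad\sigma\hbox{-a.e.\ in }\Delta.
$$
By (P5) and the Cauchy--Schwarz inequality, $k_1\geq\frac12\avg{k_1}{\Delta}$ on a subset of $\Delta$ of measure at least $2c_1\sigma(\Delta)$, with $c_1>0$ fixed. So there is $c_2>0$ such that, for Borel sets $\mathcal E\subset\Delta$,
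$$
\sigma(\mathcal E)\leq c_1\,\sigma(\Delta)\quad\Longrightarrow\quad\mu(\mathcal E)\leq(1-c_2)\,\mu(\Delta).
$$
Both measures are doubling. By Coifman and Fefferman \cite{cf}, such an implication means that $\mu\in A_\infty(\sigma)$. That is, the two measures are mutually absolutely continuous and the density satisfies a reverse H\"older inequality. A covering argument passes from small balls to all balls.
\end{proof}

\subsection{Boundary limits: proof of Theorem \ref{dahl}}

Let $\nu$ be the outer unit normal, and put $\beta_s=1/(\Gamma(s)\Gamma(1+s))$.

\begin{lem}\label{blowup} Let $\Omega$ be any bounded Lipschitz domain. Suppose that for a.e.\ $\theta$ the function $a(\theta,\cdot)$ lies between two positive constants depending on $\theta$. Let $w\in L^1(\dO)$. Then, for a.e.\ $\theta$,
$$
\operatorname*{nt-lim}_{x\to\theta}\frac{\delta\,\nabla\varphi}{\varphi}=-s\,\nu(\theta),\qquad
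\operatorname*{nt-lim}_{x\to\theta}\ \delta^{1-2s}\,\varphi\,K(w\sigma)=\beta_s\,w(\theta).
$$
\end{lem}

\begin{proof} Take a point $\theta$ at which the hypothesis on $a$ holds, $\dO$ has a tangent plane, and which is a Lebesgue point of $w$ and $\nu$. Choose coordinates with $\theta=0$ and $\nu(\theta)=-e_n$. As $r\to0$, the sets $\Omega_r=\Omega/r$ converge locally to the half-space $\mathbb H=\{x_n>0\}$. Their surface measures $\sigma_r$ converge weakly to the Lebesgue measure of $\partial\mathbb H$. Put
$$
\varphi_r(x)=\frac{\varphi(rx)}{\varphi(re_n)},\qquad G_r(x,y)=r^{n-2s}G(rx,ry).
$$

By (P1) we have $\varphi_r\leq C(1+|x|)^{\alpha_2}$ with $\alpha_2<2s$, and $\varphi_r$ decays at $\partial\Omega_r$, locally uniformly in $r$. Also $\Ds\varphi_r=O(r^{2s}/\varphi(re_n))\to0$ locally in $\Omega_r$. So every subsequential limit of $\varphi_r$ is continuous, nonnegative, $s$-harmonic in $\mathbb H$, zero outside, and equal to $1$ at $e_n$. By the uniqueness in \cite[Theorem 3.2]{bab} it is $(x_n)_+^s$. Apart from a source term which is smooth near $\dO$ and vanishes in the limit, the $\varphi_r$ are $s$-harmonic, so the convergence holds in $C^1_{loc}(\mathbb H)$. This proves the first limit.

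The functions $G_r(x,\cdot)$ are bounded by the fundamental solution, and by (P1) and (P3) they decay uniformly at $\partial\Omega_r$. By compactness and the maximum principle they converge to the Green function $G_{\mathbb H}(x,\cdot)$. Its explicit expression gives, for $\xi\in\partial\mathbb H$,
$$
M_{\mathbb H}(x,\xi):=\lim_{y\to\xi}\frac{G_{\mathbb H}(x,y)}{y_n^s}=\beta_s\,\frac{\Gamma(n/2)}{\pi^{n/2}}\,\frac{x_n^s}{|x-\xi|^n},
\qquad\int_{\partial\mathbb H}M_{\mathbb H}(x,\xi)\,d\xi=\beta_s\,x_n^{s-1}.
$$
By (P2), the quotients $G_r(x,\cdot)/\varphi_r$ are H\"older continuous up to $\partial\Omega_r$, locally uniformly in $r$. Hence their boundary values
$$
K_r(x,\xi)=r^{n-2s}\varphi(re_n)\,K(rx,r\xi),\qquad\xi\in\partial\Omega_r,
$$
converge to $M_{\mathbb H}$ when $x$ stays in a compact subset of $\mathbb H$ and $\xi$ stays bounded.

For such $x$, estimate \eqref{martin} and the hypothesis on $a(\theta,\cdot)$ give $K_r(x,\xi)\leq C(1+|\xi|)^{-n}$ on all of $\partial\Omega_r$. Since the averages $\avg{|w|}{\Delta_\rho(\theta)}$ are bounded, the part $|\xi|>N$ of the next integral is $O(1/N)$, uniformly in $r$. Therefore
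$$
r^{1-2s}\varphi(re_n)\,K(w\sigma)(rx)=\int_{\partial\Omega_r}K_r(x,\xi)\,w(r\xi)\,d\sigma_r(\xi)\ \longrightarrow\ \beta_s\,w(\theta)\,x_n^{s-1},
$$
locally uniformly in $\mathbb H$. Since $\varphi_r(x)\to x_n^s$ and $\delta(rx)/r\to x_n$, this is the second limit.
\end{proof}

\begin{proof}[Proof of Theorem \ref{dahl}] Suppose first that $\Omega$ is starlike. By \eqref{mu} and Lemma \ref{Ainfty}, $a(\theta,r)^2\asymp\avg{w}{\Delta_r(\theta)}$, and these averages tend to $w(\theta)\in(0,\infty)$ a.e. So Lemma \ref{blowup} applies to $Z=K(w\sigma)$. Its two limits give, nontangentially at a.e.\ $\theta$,
$$
\frac{\delta Z}{\varphi}\to s\,\theta\cdot\nu(\theta),\qquad\delta^{1-2s}\varphi Z\to\beta_s\,w(\theta).
$$
Since $\Omega$ is starlike, $\theta\cdot\nu\asymp1$. Dividing the two relations, we see that $k=D_s\varphi$ exists a.e., and
$$
k^2=\frac{\beta_s\,w}{s\,\theta\cdot\nu}\asymp w.
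$$
Lemma \ref{Ainfty} now gives $\avg{k^{2+2\eps}}{\Delta}\leq C\avg{k^2}{\Delta}^{1+\eps}$. By H\"older's inequality, the averages of $k$ with exponents $1$, $2$ and $2+2\eps$ are then all comparable. By \eqref{mu} they are comparable to $a(\theta,r)$. This is \eqref{RH}, with $q_0'=2+2\eps$.

In general, each point of $\dO$ has a neighbourhood in which $\Omega$ coincides with a Lipschitz domain $D$ that is star-shaped with respect to a ball: take a tall cylinder above the graph. By (P2), the quotient of the Green functions of $\Omega$ and $D$ is positive and continuous up to the boundary in a smaller neighbourhood. So the existence and positivity of $k=D_s\varphi$, and \eqref{RH} for small balls, pass from finitely many such domains to $\Omega$. Large balls follow by covering. Finally, $M(x,\theta)=K(x,\theta)\,k(\theta)$ by (P4).
\end{proof}

\subsection{The Dirichlet problem: proof of Theorem \ref{dirichlet}}

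By \eqref{RH}, $k\in L^{q_0'}$. So for $h\in L^q$ the function $\M h=K(hk\sigma)$ is $s$-harmonic in $\Omega$, and it is integrable. By \eqref{RH} we also have
$$
\int_{\Delta_R(\theta)}k\,d\sigma\asymp R^{n-1}a(\theta,R),\qquad
\int_{\Delta_R(\theta)}|h|k\,d\sigma\leq CR^{n-1}a(\theta,R)\,\avg{|h|^{q_0}}{\Delta_R(\theta)}^{1/q_0}.
$$
Let $x\in\V_2(\theta)$ and use \eqref{dyadic} with $r=2\delta(x)$. Since $\varphi(x)\leq CR^sa(\theta,R)$ for $R\geq r$,
$$
|\M h(x)|\ \leq\ C\sum_{R=2^jr}R^{s-1}\avg{|h|^{q_0}}{\Delta_R(\theta)}^{1/q_0}\ \leq\ C\,\delta(x)^{s-1}\sup_R\avg{|h|^{q_0}}{\Delta_R(\theta)}^{1/q_0}.
$$
The Hardy--Littlewood theorem gives $\|\Nt\M h\|_{L^q}\leq C\|h\|_{L^q}$ for $q>q_0$. If $h\geq0$, the first inequality in \eqref{dyadic}, with $\theta$ nearest to $x$ and $r=\delta(x)$, gives
\begin{equation}\label{below}
\M h(x)\ \geq\ c\,\delta(x)^{s-1}\operatorname*{ess\,inf}_{\dO\cap B(x,2\delta(x))}h.
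\end{equation}
In particular $\M1\asymp\delta^{s-1}$.

By \eqref{RH} and Lebesgue's theorem, the hypothesis of Lemma \ref{blowup} holds in $\Omega$. Apply the lemma with $w=hk$. Since $\varphi/\delta^s\to k>0$, we get $E(\M h)=h$ a.e.

The function $Gf+Pg$ is bounded. So it has zero trace $E$, and $u=Gf+Pg+\M h$ solves the problem with the stated estimate. If $\phi=G\psi$, then (P4) gives $D_s\phi=\int_\Omega M(x,\cdot)\psi(x)\,dx$ a.e. Also $\Ds\phi=-\int_\Omega P(x,\cdot)\psi(x)\,dx$ outside $\overline\Omega$. Formula \eqref{parts} now follows from Fubini's theorem.

For uniqueness, apply the next lemma to the absolute value of the difference of two solutions.\qed

\begin{lem}[Maximum principle]\label{mp} Let $v\in L^1(\Omega)\cap C(\Omega)$ be nonnegative and zero outside $\Omega$, with $\Ds v\leq0$ in $\Omega$. If $\Nt v\in L^q(\dO)$ for some $q>q_0$, and $Ev=0$ a.e., then $v=0$.
\end{lem}

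\begin{proof} Let $h_\eps(\theta)$ be the supremum of $\delta^{1-s}v$ over $\V_2(\theta)\cap\{\delta\leq\eps\}$. If $\delta(x)\leq\eps$, then $h_\eps\geq\delta(x)^{1-s}v(x)$ on $\dO\cap B(x,2\delta(x))$. By \eqref{below}, $v\leq C\,\M h_\eps$ in $\{\delta\leq\eps\}$, with $C$ independent of $\eps$. The maximum principle in $\{\delta>\eps\}$ extends this inequality to $\Omega$. Since $h_\eps\leq\Nt v$ and $h_\eps\to0$ a.e., we have $\M h_\eps\to0$ by dominated convergence.
\end{proof}

\section{The semilinear problem}\label{sec-nl}

By (P1) and \eqref{RH}, $\varphi(y)\asymp\delta(y)^{s+1-n}\int_{\dO\cap B(y,N\delta(y))}k\,d\sigma$ for each $N\geq2$. Fubini's theorem then gives, for any measurable $\psi\geq0$,
\begin{equation}\label{fubini}
\int_\Omega\psi\,\varphi\,dy\ \asymp\ \int_{\dO}k(\theta)\int_{\V_N(\theta)}\psi\,\delta^{s+1-n}\,dy\,d\sigma(\theta).
\end{equation}

\begin{lem}\label{finite} Let $u$ be a solution of \eqref{nl} with $\delta^{1-s}u$ bounded. Then, for a.e.\ $\theta$ and every $N$,
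$$
\int_{\V_N(\theta)}F(u)\,\delta^{s+1-n}\,dy<\infty.
$$
\end{lem}

\begin{proof} For large $C$ the function $C\,\M1-u$ is nonnegative, and its fractional Laplacian in $\Omega$ is $F(u)$. It therefore dominates $G[F(u)]$. Evaluating at $x_0$ we get $\int F(u)\varphi<\infty$. Now use \eqref{fubini} and $k>0$.
\end{proof}

\subsection{Prescribed trace: proof of Theorem \ref{general}}

The substitution $t=\rho^{s-1}$ shows that \eqref{cond} is equivalent to the convergence of $\int_0^1F(c\rho^{s-1})\rho^s\,d\rho$ for one, and then every, $c>0$.
\smallskip

{\it Necessity.} Choose $\theta$ with $Eu(\theta)=h(\theta)>0$ at which Lemma \ref{finite} holds and $\dO$ has a tangent plane. Then $\V_2(\theta)$ contains a truncated circular cone in which $u\geq c\,\delta^{s-1}$. The lemma gives \eqref{cond}.
\smallskip

{\it Existence.} Fix $C_0$ with $\M h\leq C_0\delta^{s-1}$, and put
$$
\psi=F(C_0\delta^{s-1}),\qquad I(R)=\int_0^{R}F(C_0\rho^{s-1})\,\rho^s\,d\rho.
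$$
Thus $I$ is finite and $I(0^+)=0$. We have $|\V_2(\theta)\cap\{\rho<\delta\leq2\rho\}|\leq C\rho^n$, and $F$ is monotone. So \eqref{fubini} and \eqref{RH} give
$$
\int_{\Omega\cap B(\theta,R)}\psi\,\varphi\ \leq\ C\,R^{n-1}a(\theta,R)\,I(R).
$$
Let $x\in\Omega$, $\delta=\delta(x)$, and let $\theta$ be a nearest boundary point. The ball $B(x,\delta/2)$ contributes to $G\psi(x)$ at most $C\delta^{2s}F(C_0(\delta/2)^{s-1})\leq C\delta^{s-1}I(\delta)$. Split the rest of $\Omega$ into dyadic annuli around $\theta$ and use (P3):
$$
G\psi(x)\ \leq\ C\delta^{s-1}I(\delta)+C\sum_{R=2^j\delta\leq2d}\frac{\varphi(x)\,I(R)}{R\,a(\theta,R)}
\ \leq\ C\delta^{s-1}\sum_{j\geq0}2^{-j(1-s)}I\big(\min\{2^j\delta,2d\}\big).
$$
Hence $\delta^{1-s}G\psi\to0$ uniformly as $\delta\to0$.

The map $v\mapsto G\big[F((\M h-v)_+)\big]$ sends the set $\{v\in L^1(\Omega):0\leq v\leq G\psi\}$ into itself. It is continuous by dominated convergence, and compact by interior H\"older estimates. Let $v$ be a fixed point, given by Schauder's theorem, and put $u=\M h-v$. Then $\Ds u=-F(u_+)$. By Kato's inequality $(-u)_+$ is $s$-subharmonic, and $(-u)_+\leq G\psi$. So $u\geq0$ by Lemma \ref{mp}. Finally $0\leq\M h-u\leq G\psi=o(\delta^{s-1})$, whence $Eu=h$.
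\smallskip

{\it Uniqueness.} If $u_1$ and $u_2$ are two such solutions, $|u_1-u_2|$ is $s$-subharmonic by Kato's inequality, and Lemma \ref{mp} applies.\qed

\subsection{Large solutions: proof of Theorem \ref{power}}

If $p<\frac{1+s}{1-s}$, then \eqref{cond} holds. Theorem \ref{general} with $h=1$ gives a solution with $u\geq c\,\delta^{s-1}$ near $\dO$, which is large.

For the remaining exponents we need an a priori bound. Put $j_r(x)=(r+|x|)^{-n-2s}$.

\begin{lem}\label{KO} Let $p>1+2s$ and $F(t)=t^p$. Every solution of \eqref{nl} satisfies
$$
u(x)+\delta(x)^{2s}\,(j_{\delta(x)}*u)(x)\ \leq\ C\,\delta(x)^{-2s/(p-1)}.
$$
\end{lem}

\begin{proof} If $v\geq0$ is $s$-subharmonic in $B(x,r)$, we may average the mean value inequality over the radii in $(r/4,r/2)$. This gives
\begin{equation}\label{mean}
v(x)\leq Cr^{2s}(j_r*v)(x).
\end{equation}
We first prove that
\begin{equation}\label{local}
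u(x)^p\leq C\,(j_r*u)(x)\qquad\hbox{for }r\leq\delta(x).
\end{equation}
Let $m=(j_r*u)(x)$. Testing the equation with a smooth cutoff of $B(x,r)$, we get $\int_{B(x,r/2)}u^p\leq Cr^nm$. The function $u_1=u\mathbf 1_{B(x,r/2)}$ satisfies $\Ds u_1+u_1^p\leq C_1m$ in $B(x,r/4)$. So $v=(u_1-(C_1m)^{1/p})_+$ is $s$-subharmonic there. By \eqref{mean} and H\"older's inequality, $v(x)\leq Cr^{-n}\int u_1\leq Cm^{1/p}$. This proves \eqref{local}.

Now let $R=\delta(x)$ and $m=(j_R*u)(x)$, which is finite because $u\in L^1$. Split $\Omega$ into the sets $\Omega_R=\{\delta\geq R\}$ and $\Omega_r=\{r\leq\delta<2r\}$, where $r=2^{-i}R$, $i\geq1$. For all these $r\leq R$,
$$
\int_{\Omega_r}j_R(x-y)\,dy\leq C\,r\,R^{-1-2s},\qquad j_R*j_r\leq C\,r^{-2s}j_R.
$$
The first estimate holds because $\dO$ is Lipschitz. Use \eqref{local} with radius $r$ on $\Omega_r$, and then H\"older's inequality:
$$
m\ \leq\ C\sum_r\big(rR^{-1-2s}\big)^{1/p'}\big(r^{-2s}m\big)^{1/p}\ \leq\ C\,R^{-2s}m^{1/p}.
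$$
The series converges since $p>1+2s$. Thus $m\leq CR^{-2sp/(p-1)}$, and \eqref{local} completes the proof.
\end{proof}

Let $p\geq\frac{1+s}{1-s}$, so that $p>1+2s$ and $\frac{2s}{p-1}\leq1-s$. Let $u$ be a solution. By Lemma \ref{KO}, $\delta^{1-s}u$ is bounded. By Lemma \ref{mp}, it is enough to show that $Eu=0$ a.e.

If $p>\frac{1+s}{1-s}$, this follows at once from Lemma \ref{KO}. If $p=\frac{1+s}{1-s}$, Lemma \ref{finite} says that for a.e.\ $\theta$ and every $N$
$$
\int_{\V_N(\theta)}\big(\delta^{1-s}u\big)^p\,\frac{dy}{\delta^n}<\infty.
$$
By Lemma \ref{KO} and the interior H\"older estimate, the functions $z\mapsto\delta(x)^{1-s}u(x+\delta(x)z)$, $x\in\Omega$, are equicontinuous on $B_{1/4}$. Suppose that $\delta^{1-s}u$ stayed above a positive constant along a sequence tending nontangentially to $\theta$. It would then stay above half that constant on infinitely many disjoint balls of radius $\asymp\delta$ in some $\V_N(\theta)$, and the integral would diverge. So $Eu=0$ a.e.\ in this case too.\qed

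\appendix

\section{Asymptotics as $s\downarrow0$}

We prove the upper bound in \eqref{twosided}. The first order term of $\tau_s$ at $s=0$ was computed for smooth domains in \cite{jsw}. We need only one inequality, but in every bounded open set.

For $y\in\Omega$ let $\kappa_s(y)=\mathcal A(n,s)\int_{\R^n\setminus\Omega}|y-z|^{-n-2s}\,dz$. We have
$$
\frac{\mathcal A(n,s)\,|S^{n-1}|}{2s}=\frac{4^s\,\Gamma(n/2+s)}{\Gamma(n/2)\,\Gamma(1-s)}=1+s\varrho+O(s^2),\qquad\varrho=\Gamma'(1)-\log c_n.
$$
Therefore $(\kappa_s-1)/s\to\varrho-2\log R_\Omega$ locally uniformly in $\Omega$, and the limit is continuous. Since $\Omega$ is bounded, $(\kappa_s-1)/s\geq-C$ in $\Omega$ for small $s$.

Let $G_s$ be the Green function of $\Ds$ in $\Omega$, and fix $x\in\Omega$. Compare with the explicit torsion functions of balls inside and around $\Omega$. As $s\to0$, the measure $G_s(x,y)\,dy$ has total mass at most $1+o(1)$, and it gives mass at least $1-o(1)$ to each ball centred at $x$. Moreover $\int_\Omega G_s(x,y)\kappa_s(y)\,dy\leq1$, since this is the probability of leaving $\Omega$ by a jump. Hence
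$$
\limsup_{s\downarrow0}\frac{\log\tau_s(x)}{s}\ \leq\ \limsup_{s\downarrow0}\frac{\tau_s(x)-1}{s}\ \leq\ -\liminf_{s\downarrow0}\int_\Omega G_s(x,y)\,\frac{\kappa_s(y)-1}{s}\,dy\ \leq\ 2\log R_\Omega(x)-\varrho.
$$
Since $\Gamma(1+s)^{1/s}\to e^{\Gamma'(1)}$, we get $\limsup_{s\downarrow0}(\Gamma(1+s)\tau_s(x))^{1/s}\leq c_nR_\Omega(x)^2$. By \eqref{mono}, the same bound holds for every $s\in(0,1]$. The proof of Theorem \ref{orders} is complete.\qed

\section{Cones: proof of Corollary \ref{cones}}

Let $\Omega=\mathcal C\cap B_1$ and $\vartheta=|\Omega|/|B_1|$, and fix a unit vector $z\in\mathcal C$. We use the uniform boundary Harnack principle of Bogdan, Kulczycki and Kwa\'snicki \cite{bkk}. In an arbitrary open set $\mathcal C$, it says that a nonnegative function which is regular $s$-harmonic in $\mathcal C\cap B_1$, vanishes in $B_1\setminus\mathcal C$ and is not identically zero is comparable in $B_{1/2}$ to $\tau_s^{\mathcal C\cap B_1}$. Hence
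$$
\tau_s(rz)\asymp r^{\gamma_s(\mathcal C)}\qquad\hbox{as }r\downarrow0.
$$
By \eqref{mono}, $\gamma_s/s\leq\gamma_t/t$ for $s<t$.

We have $\delta(rz)\asymp r$, and $|rz-y|^{-n}=|y|^{-n}(1+O(r/|y|))$ for $|y|>2r$. It follows that
$$
\log R_\Omega(rz)=\log r+\vartheta\log\frac1r+O(1).
$$
So \eqref{twosided} gives $r^{\gamma_s}\leq Cr^{2s(1-\vartheta)}$, that is, $\gamma_s\geq2s(1-\vartheta)$. For two disjoint cones $\vartheta_1+\vartheta_2\leq1$. For a half-space $\gamma_s=s$.\qed

\begin{thebibliography}{99}\small

\bibitem{a1} N. Abatangelo. Large $s$-harmonic functions and boundary blow-up solutions for the fractional Laplacian. {\em Discrete Contin. Dyn. Syst.}, 35:5555--5607, 2015.

\bibitem{a2} N. Abatangelo. Very large solutions for the fractional Laplacian: towards a fractional Keller--Osserman condition. {\em Adv. Nonlinear Anal.}, 6:383--405, 2017.

\bibitem{acf} H. W. Alt, L. A. Caffarelli, and A. Friedman. Variational problems with two phases and their free boundaries. {\em Trans. Amer. Math. Soc.}, 282:431--461, 1984.

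\bibitem{bab} R. Ba\~nuelos and K. Bogdan. Symmetric stable processes in cones. {\em Potential Anal.}, 21:263--288, 2004.

\bibitem{bb} M. Ben Chrouda and M. Ben Fredj. Blow up boundary solutions of some semilinear fractional equations in the unit ball. arXiv:1511.02162.

\bibitem{bvw} I. Bio\v ci\'c, Z. Vondra\v cek, and V. Wagner. Semilinear equations for non-local operators: beyond the fractional Laplacian. arXiv:2010.06240.

\bibitem{b97} K. Bogdan. The boundary Harnack principle for the fractional Laplacian. {\em Studia Math.}, 123:43--80, 1997.

\bibitem{b99} K. Bogdan. Representation of $\alpha$-harmonic functions in Lipschitz domains. {\em Hiroshima Math. J.}, 29:227--243, 1999.

\bibitem{bkk} K. Bogdan, T. Kulczycki, and M. Kwa\'snicki. Estimates and structure of $\alpha$-harmonic functions. {\em Probab. Theory Related Fields}, 140:345--381, 2008.

\bibitem{bkn} K. Bogdan, T. Kulczycki, and A. Nowak. Gradient estimates for harmonic and $q$-harmonic functions of symmetric stable processes. {\em Illinois J. Math.}, 46:541--556, 2002.

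\bibitem{caffsil} L. Caffarelli and L. Silvestre. An extension problem related to the fractional Laplacian. {\em Comm. Partial Differential Equations}, 32:1245--1260, 2007.

\bibitem{cfq} H. Chen, P. Felmer, and A. Quaas. Large solutions to elliptic equations involving fractional Laplacian. {\em Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire}, 32:1199--1228, 2015.

\bibitem{cs} Z.-Q. Chen and R. Song. Two-sided eigenvalue estimates for subordinate processes in domains. {\em J. Funct. Anal.}, 226:90--113, 2005.

\bibitem{cf} R. R. Coifman and C. Fefferman. Weighted norm inequalities for maximal functions and singular integrals. {\em Studia Math.}, 51:241--250, 1974.

\bibitem{dahlberg} B. E. J. Dahlberg. Estimates of harmonic measure. {\em Arch. Rational Mech. Anal.}, 65:275--288, 1977.

\bibitem{deblassie} R. D. DeBlassie. Higher order PDEs and symmetric stable processes. {\em Probab. Theory Related Fields}, 129:495--536, 2004.

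\bibitem{dlg} J.-S. Dhersin and J.-F. Le Gall. Wiener's test for super-Brownian motion and the Brownian snake. {\em Probab. Theory Related Fields}, 108:103--129, 1997.

\bibitem{fh} S. Friedland and W. K. Hayman. Eigenvalue inequalities for the Dirichlet problem on spheres and the growth of subharmonic functions. {\em Comment. Math. Helv.}, 51:133--161, 1976.

\bibitem{grubb} G. Grubb. Local and nonlocal boundary conditions for $\mu$-transmission and fractional elliptic pseudodifferential operators. {\em Anal. PDE}, 7:1649--1682, 2014.

\bibitem{il} H. Ishii and P.-L. Lions. Viscosity solutions of fully nonlinear second-order elliptic partial differential equations. {\em J. Differential Equations}, 83:26--78, 1990.

\bibitem{jak} T. Jakubowski. The estimates for the Green function in Lipschitz domains for the symmetric stable processes. {\em Probab. Math. Statist.}, 22:419--441, 2002.

\bibitem{jsw} S. Jarohs, A. Salda\~na, and T. Weth. A new look at the fractional Poisson problem via the logarithmic Laplacian. {\em J. Funct. Anal.}, 279:108732, 2020.

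\bibitem{jk1} D. S. Jerison and C. E. Kenig. An identity with applications to harmonic measure. {\em Bull. Amer. Math. Soc.}, 2:447--451, 1980.

\bibitem{jk2} D. S. Jerison and C. E. Kenig. Boundary behavior of harmonic functions in non-tangentially accessible domains. {\em Adv. Math.}, 46:80--147, 1982.

\bibitem{keller} J. B. Keller. On solutions of $\Delta u=f(u)$. {\em Comm. Pure Appl. Math.}, 10:503--510, 1957.

\bibitem{labutin} D. A. Labutin. Wiener regularity for large solutions of nonlinear equations. {\em Ark. Mat.}, 41:307--339, 2003.

\bibitem{lr} T. Lindvall and L. C. G. Rogers. Coupling of multidimensional diffusions by reflection. {\em Ann. Probab.}, 14:860--872, 1986.

\bibitem{mr} K. Michalik and M. Ryznar. Relative Fatou theorem for $\alpha$-harmonic functions in Lipschitz domains. {\em Illinois J. Math.}, 48:977--998, 2004.

\bibitem{nv} P.-T. Nguyen and L. V\'eron. Boundary singularities of solutions to semilinear fractional equations. {\em Adv. Nonlinear Stud.}, 18:237--267, 2018.

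\bibitem{osserman} R. Osserman. On the inequality $\Delta u\geq f(u)$. {\em Pacific J. Math.}, 7:1641--1647, 1957.

\bibitem{rs1} X. Ros-Oton and J. Serra. The Dirichlet problem for the fractional Laplacian: regularity up to the boundary. {\em J. Math. Pures Appl.}, 101:275--302, 2014.

\bibitem{rs2} X. Ros-Oton and J. Serra. The Pohozaev identity for the fractional Laplacian. {\em Arch. Ration. Mech. Anal.}, 213:587--628, 2014.

\bibitem{ttv} S. Terracini, G. Tortone, and S. Vita. On $s$-harmonic functions on cones. {\em Anal. PDE}, 11:1653--1691, 2018.

\bibitem{tvz} S. Terracini, G. Verzini, and A. Zilio. Uniform H\"older regularity with small exponent in competition-fractional diffusion systems. {\em Discrete Contin. Dyn. Syst.}, 34:2669--2691, 2014.

\end{thebibliography}

\end{document}
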